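\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title[The Vlasov--Maxwell system in dimension two]{Large solutions of the Vlasov--Maxwell system in dimension two via a hyperboloidal Morawetz inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We investigate the long time behavior of the relativistic Vlasov--Maxwell system
\[
(VM)\quad \partial_tf+\hat p\cdot\nabla_xf+(E+B\hat p^\perp)\cdot\nabla_pf=0,\qquad x,p\in\R^2,
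\]
for one species of particles with total charge $M>0$ and data of arbitrary size. The Coulomb tail of the field has infinite energy and acts on the particles for all time. A change of variables onto the Poincar\'e disc turns $(VM)$ into an autonomous dissipative system with finite energy. We deduce, with no symmetry assumption, that no solution scatters or disperses at the linear rate: the charge concentrates on the light cone and, possibly, on analytic filaments. For rotation invariant data we determine the asymptotic state. It depends on $M$ only, and $|p|/\log t$ becomes uniformly distributed in $[0,M/2\pi]$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent A collisionless plasma in the plane, made of particles of unit mass and charge, obeys the relativistic Vlasov--Maxwell system
\begin{equation}\label{VM}
\begin{cases}
\partial_tf+\hat p\cdot\nabla_xf+(E+B\hat p^\perp)\cdot\nabla_pf=0,\\
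\partial_tE=\nabla^\perp B-j,\qquad \partial_tB=-\curl E,\qquad \dv E=\rho .
\end{cases}
\end{equation}
Here $f(t,x,p)\geq0$ is the density of particles, $E(t,x)\in\R^2$ and $B(t,x)\in\R$ are the electric and magnetic fields, and
\[
p^0=\sqrt{1+|p|^2},\qquad \hat p=\frac p{p^0},\qquad \rho=\int_{\R^2}f\,dp,\qquad j=\int_{\R^2}\hat pf\,dp .
\]
We write $v^\perp=(v_2,-v_1)$, $\nabla^\perp=(\partial_2,-\partial_1)$ and $\curl E=\partial_1E_2-\partial_2E_1$.

In three dimensions, small solutions disperse at the rate of free transport \cite{GSt} and scatter up to a logarithmic correction of the trajectories \cite{Bi,PB}. In the plane, Glassey and Schaeffer \cite{GS1,GS2} proved that smooth data of any size produce global solutions, see also \cite{LS}. Their estimates do not tell what these solutions look like for large $t$. The available information concerns reduced models. We refer to \cite{BKR,GPS1,GPS2} for one space dimension and to \cite{DR} for the planar Vlasov--Poisson system. The work closest to ours is that of Ben-Artzi, Morisse and Pankavich \cite{BMP}. For radial solutions of the planar Vlasov--Poisson system, classical or relativistic, they found the order of growth of the largest momentum and ruled out scattering. In that setting there is neither a magnetic field nor radiation.

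The aim of this paper is to describe the large solutions of the full system \eqref{VM}. Two features of dimension two stand in the way. The field of a net charge decays like $1/|x|$, so the total energy is infinite and the force along a free trajectory is not integrable. Moreover, the Maxwell stress tensor is no longer traceless, so the conformal identities of dimension three are lost.

\medskip

\noindent We set $M=\iint f_0\,dxdp$ and $\kappa=M/2\pi$, and we assume that the data $(f_0,E_0,B_0)$ satisfy:
\begin{itemize}
\item[$(H_1)$] $f_0\in C_c^\infty(\R^4)$ is nonnegative with $M>0$, the fields $E_0,B_0$ are smooth, and $\dv E_0=\int f_0\,dp$;
\item[$(H_2)$] for some $R\geq2$ one has $f_0=0$, $B_0=0$ and $\curl E_0=0$ when $|x|\geq R$, and $E_0(x)=\kappa x/|x|^2+O(|x|^{-2})$ as $|x|\to\infty$.
\end{itemize}
In our last theorem we also require:
\begin{itemize}
\item[$(H_3)$] $f_0(Ox,Op)=f_0(x,p)$, $E_0(Ox)=OE_0(x)$ and $B_0(Ox)=B_0(x)$ for every $O\in SO(2)$.
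\end{itemize}

\noindent These hypotheses call for some comments:
\begin{itemize}
\item none of them restricts the size of the data;
\item $(H_2)$ holds when $B_0$ has compact support and $E_0$ is the Coulomb field of the initial charge plus a compactly supported solenoidal field;
\item $(H_3)$ allows the plasma to swirl, to generate a magnetic field and to radiate. If the data are also invariant under reflections, then $B\equiv0$ and one recovers the radial relativistic Vlasov--Poisson system.
\end{itemize}

\noindent It is convenient to prescribe the data at time $t_0=R+1$. For $|x|<t$ we define
\[
\tau=\sqrt{t^2-|x|^2},\qquad \gamma=\frac{tp^0-x\cdot p}{\tau}\geq1 .
\]
Thus $\gamma$ is the energy of a particle as measured by an observer who moves with velocity $x/t$.

\begin{thm}\label{thm_A}
Assume $(H_1)$--$(H_2)$. Then
\begin{equation}\label{Mor}
\iint_{\{\tau\geq t_0\}}\left(\int_{\R^2}(\gamma^2-1)f\,\frac{dp}{p^0}+\frac{(tB-x\cdot E^\perp)^2}{\tau^2}\right)\frac{dx\,dt}{\tau}<\infty,
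\end{equation}
and $\iint(\gamma-1)f(t,x,p)\,dxdp$ stays bounded as $t\to\infty$.
\end{thm}

\noindent The rescaled densities $\mu_t=t^2\rho(t,tx)\,dx$ are measures of mass $M$ on the unit disc $\D$. For free transport they converge to an absolutely continuous measure. For \eqref{VM} this never happens.

\begin{thm}\label{thm_B}
Assume $(H_1)$--$(H_2)$. Then, as $t\to\infty$:
\begin{itemize}
\item[(i)] every weak limit point of $\mu_t$ is carried by the union of $\partial\D$ and countably many real analytic arcs;
\item[(ii)] $t^{2-2/\alpha}\|\rho(t)\|_{L^\alpha}\to\infty$ for every $1<\alpha\leq\infty$;
\item[(iii)] if the momentum distribution $\int f(t,x,\cdot)\,dx$ converges vaguely, its limit is a singular measure. In particular, there is no function $\Xi(t,p)$ such that $f(t,x+\Xi(t,p),p)$ converges in $L^1(\R^4)$, so that both scattering and modified scattering fail.
\end{itemize}
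\end{thm}

\begin{thm}\label{thm_C}
Assume $(H_1)$--$(H_3)$. Then, for every bounded continuous function $\varphi$,
\begin{multline}\label{law}
\lim_{t\to\infty}\iint\varphi\left(\frac x{|x|},\,\frac p{\log t},\,\frac{(t-|x|)\log^2t}{t}\right)f(t,x,p)\,dxdp\\
=\int_0^\kappa\!\!\int_{S^1}\varphi\left(\omega,\,m\omega,\,\frac1{2m^2}\right)d\omega\,dm ,
\end{multline}
where $d\omega$ denotes arc length. Furthermore,
\begin{equation}\label{kin}
\iint p^0f\,dxdp=\left(\frac{M^2}{4\pi}+o(1)\right)\log t,\qquad \int_{|x|\leq t}(|E|^2+B^2)\,dx=o(\log t).
\end{equation}
\end{thm}

\begin{Rem}
By \eqref{law}, the plasma forms a layer of width $t/\log^2t$ behind the light cone, and the distribution of $p/\log t$ tends to $|p|^{-1}\mathbf 1_{\{|p|\leq\kappa\}}\,dp$. In particular $\liminf t^2(\log t)^{-2}\|\rho(t)\|_\infty\geq\kappa^3$.
\end{Rem}

\begin{Rem}
Without $(H_3)$ our description of the asymptotic state is not complete. The limiting equations of Section \ref{profiles} have solutions carried by arcs, and we do not know whether a smooth solution of \eqref{VM} can approach one of them. Accordingly, \eqref{law} is proved for rotation invariant data only.
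\end{Rem}

\subsection*{Overview} Lyapunov functionals in self-similar variables are a classical source of dispersion estimates for the Vlasov--Poisson system \cite{IR,Pe,DR}. In one dimension they are accompanied by a universal asymptotic profile \cite{BKR}. For a relativistic equation the natural slices are the hyperboloids $\tau=\mathrm{const}$, introduced in \cite{Kl} and adapted to transport equations in \cite{FJS}. The multiplier $\partial_\tau$ is familiar from wave maps in $2+1$ dimensions \cite{ST}.

Our starting observation is that this multiplier also has a sign for \eqref{VM}, and that it is compatible with a nonzero charge. In the conformal coordinates of the Poincar\'e disc, the electric energy of a hyperboloid is an unweighted $L^2$ norm. The Coulomb tail, whose energy diverges logarithmically on $\{t=\mathrm{const}\}$, becomes a bounded field near $\partial\D$.

The resulting dissipation does not contain the electric field, and recovering it is the main task. Without symmetry we use the sign of the charge twice: first to remove the solenoidal part of the field, and then to pass to the limit in the stress tensor by Delort's theorem \cite{De}. In the symmetric case we use a multiplier which depends on the enclosed charge. This is a variant of the one-dimensional interaction functionals of Bony \cite{Bo} and of Glassey, Pankavich and Schaeffer \cite{GPS1}. Its quadratic term is not quite positive here, and the defect is controlled by the conservation of angular momentum.

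\medskip

\noindent Section \ref{prelim} collects the known facts that we need. Theorem \ref{thm_A} is proved in Section \ref{morawetz} and Theorem \ref{thm_B} in Section \ref{profiles}. Section \ref{radial} develops the estimates for rotation invariant solutions, from which Theorem \ref{thm_C} is derived in Section \ref{final}. Constants $C$ may depend on the data, but never on time.

\section{Preliminaries}\label{prelim}

\noindent We begin with the existence theorem.

\begin{Prop}[Glassey--Schaeffer \cite{GS1,GS2}]
Under $(H_1)$--$(H_2)$, system \eqref{VM} has a unique $C^1$ solution for $t\geq t_0$. One has $0\leq f\leq\|f_0\|_\infty$, and the support of $f$ is bounded on bounded time intervals.
\end{Prop}

\begin{Rem}
The infinite energy of the tail is harmless on bounded time intervals, because signals travel with speed at most one. For the same reason,
\begin{equation}\label{ext}
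f=0,\qquad B=0,\qquad E=E_0(x)\qquad\text{for }|x|\geq t-1 .
\end{equation}
In particular $\tau^2\geq t$ on the support of $f$.
\end{Rem}

\noindent To a vector field $v$ on $\D$ we associate $\Phi_v=(v_1-iv_2)^2$. Up to constant factors, the real and imaginary parts of $\Phi_v$ are the entries of the tensor $v\otimes v-\frac12|v|^2I$. This tensor is divergence free if and only if $\Phi_v$ is holomorphic. The next result is a local form of Delort's theorem \cite{De}. We include the short argument, in the spirit of \cite{Sc}.

\begin{Prop}\label{delort}
Let $v_k\rightharpoonup v$ in $L^2(\D;\R^2)$, with $\curl v_k=0$ and $\dv v_k\geq0$. Then $\Phi_{v_k}\to\Phi_v$ in the sense of distributions.
\end{Prop}

\begin{proof}
Fix $\varphi\in C_c^\infty(\D)$ and a cut-off $\zeta\geq0$ equal to $1$ near the support of $\varphi$. The positive measures $\nu_k=\zeta\dv v_k$ converge weakly to $\nu=\zeta\dv v$. All of them belong to $H^{-1}$, so they have finite logarithmic energy and no atoms. Let $c_k=(2\pi z)^{-1}\ast\nu_k$ and $c=(2\pi z)^{-1}\ast\nu$. Near the support of $\varphi$, the functions $v_{k,1}-iv_{k,2}-c_k$ are holomorphic and converge as distributions, hence locally uniformly. It is therefore enough to show that $\int\varphi c_k^2\to\int\varphi c^2$. By Fubini's theorem,
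\[
\int\varphi c_k^2=\iint\frac{\psi(y)-\psi(y')}{y-y'}\,d\nu_k(y)\,d\nu_k(y'),\qquad \psi(y)=\frac1{4\pi^2}\int\frac{\varphi(z)}{z-y}\,dz ,
\]
where $dz$ is Lebesgue measure, and the same holds for $c$ and $\nu$. The kernel is bounded, and it is continuous off the diagonal, which is a null set for $\nu\otimes\nu$. The claim follows.
\end{proof}

\noindent Functions with holomorphic $\Phi_{\nabla h}$ have been studied in connection with Ginzburg--Landau vortices \cite{SS,Le,Ro}. We only need the following simple case.

\begin{Prop}\label{arcs}
Let $h\in H^1(\D)$ be such that $\Delta h\geq0$ and $\Phi=\Phi_{\nabla h}$ is holomorphic. Then the measure $\Delta h$ is carried by countably many real analytic arcs.
\end{Prop}

\begin{proof}
If $\Phi\equiv0$, then $h$ is constant. Otherwise $\Phi$ has countably many zeros, and these carry no mass since $\Delta h\in H^{-1}$. Near any other point, a primitive $\zeta_1+i\zeta_2$ of $\sqrt\Phi$ is a conformal coordinate, in which $\partial_{\zeta_2}h=0$ and $|\partial_{\zeta_1}h|=1$ almost everywhere. On a small square, $h$ is thus a function of $\zeta_1$ alone. It is convex because $\Delta h\geq0$, so its derivative jumps at most once. Hence $\Delta h$ is locally carried by one curve $\{\zeta_1=\mathrm{const}\}$.
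\end{proof}

\noindent Finally, we recall Hardy's inequality on the disc:
\begin{equation}\label{hardy}
\int_\D\frac{\zeta^2}{(1-|z|^2)^2}\,dz\leq\int_\D|\nabla\zeta|^2\,dz,\qquad\zeta\in H^1_0(\D).
\end{equation}

\section{A Morawetz inequality on hyperboloids}\label{morawetz}

\noindent We parametrize the region $\{\tau\geq t_0\}$ by $s\geq s_0=\log t_0$ and $z\in\D$, through
\[
\tau=e^s,\qquad x=\tau\Lambda z,\qquad t=\tau(\Lambda-1),\qquad\Lambda=\frac2{1-|z|^2}.
\]
If $|z|=\tanh(\chi/2)$, then $t=\tau\cosh\chi$ and $|x|=\tau\sinh\chi$. The Minkowski metric becomes $-d\tau^2+\tau^2\Lambda^2|dz|^2$, and $dt\,dx=\tau^2\Lambda^2d\tau\,dz$.

The orthonormal frame $\partial_\tau$, $(\tau\Lambda)^{-1}\partial_{z_1}$, $(\tau\Lambda)^{-1}\partial_{z_2}$ is the standard one boosted with velocity $x/t$. In this frame the momentum $(p^0,p)$ has components $(\gamma,q)$, where $\gamma=\sqrt{1+|q|^2}$ and $dq/\gamma=dp/p^0$. We write $\hat q=q/\gamma$.

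Let $E',B'$ be the components of the field in the same frame, and set
\[
\cE=\tau\Lambda E',\quad\cB=\tau B',\quad g=\tau^2\Lambda^2f,\quad\varrho=\int g\,dq,\quad\cJ=\frac1\Lambda\int\hat q\,g\,dq .
\]
The Faraday form and its dual are
\begin{align*}
F&=E_i\,dx_i\wedge dt+B\,dx_1\wedge dx_2=\cE_i\,dz_i\wedge d\tau+\tau\Lambda^2\cB\,dz_1\wedge dz_2,\\
G&=B\,dt+E_1dx_2-E_2dx_1=\cB\,ds+\cE_1dz_2-\cE_2dz_1 .
\end{align*}
Evaluating $G$ on $\partial_s=t\partial_t+x\cdot\nabla_x$ gives $\cB=tB-x\cdot E^\perp$. Maxwell's equations say that $dF=0$ and that $dG$ is the current, that is,
\begin{equation}\label{max}
\partial_s\cE=\nabla^\perp\cB-\cJ,\qquad\Lambda^2(\partial_s+1)\cB=-\curl\cE,\qquad\dv\cE=\varrho .
\end{equation}
The covector momentum of a particle is $\tau\Lambda q$, and $\nabla\log\Lambda=\Lambda z$. Hence the characteristics solve
\begin{equation}\label{char}
\frac{dz}{ds}=\frac{\hat q}\Lambda,\qquad\frac{d(\Lambda q)}{ds}=-\Lambda q+\frac{|q|^2}\gamma\Lambda z+\cE+\Lambda\cB\hat q^\perp ,
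\end{equation}
and consequently
\begin{equation}\label{dgamma}
\frac{d\gamma}{ds}=-\frac{|q|^2}\gamma+\frac{\hat q\cdot\cE}\Lambda .
\end{equation}

Every characteristic in the support of $f$ meets each hyperboloid $\{s=\mathrm{const}\}$ exactly once. By Liouville's theorem, $g\,dzdq$ is the image of $f_0\,dxdp$ under the flow. We denote integration against this measure by $\langle\,\cdot\,\rangle$, and we use the same bracket for quantities attached to characteristics. By \eqref{ext}, $g$ has compact support in $\D\times\R^2$ on bounded intervals of $s$.

\subsection{Proof of Theorem \ref{thm_A}}
Define
\[
L(s)=\langle\gamma-1\rangle+\frac12\int_\D(|\cE|^2+\Lambda^2\cB^2)\,dz,\qquad D(s)=\Big\langle\frac{|q|^2}\gamma\Big\rangle+\int_\D\Lambda^2\cB^2\,dz .
\]
Near $\partial\D$ the solution is given by \eqref{ext}, so there $G=\kappa\,d\theta+O(|x|^{-2})\,dx$, where $\theta$ is the polar angle. Since $|x|=\tau\Lambda|z|$ and $|\nabla_zx|\leq C\tau\Lambda^2$, both $\cE$ and $\Lambda\cB$ are bounded up to $\partial\D$ on bounded intervals of $s$. In particular $L$ is finite.

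From \eqref{max} and \eqref{dgamma} we obtain
\begin{multline}\label{local}
\partial_s\left(\int(\gamma-1)g\,dq+\frac{|\cE|^2+\Lambda^2\cB^2}2\right)+\dv\left(\frac1\Lambda\int(\gamma-1)\hat q\,g\,dq+\cB\cE^\perp\right)\\
=-\int\frac{|q|^2}\gamma g\,dq-\Lambda^2\cB^2 .
\end{multline}
The flux vanishes on $\partial\D$. Therefore
\begin{equation}\label{lyap}
L'=-D,\qquad\int_{s_0}^\infty D\,ds\leq L(s_0).
\end{equation}
In the original variables, the last integral is the left hand side of \eqref{Mor}.

Next, let $T\geq t_0^2$ and integrate \eqref{local} over the compact region $\{\tau^2\geq T,\ t\leq T\}$. Its upper boundary contains the support of $f(T)$. This boundary is the graph $s=\log T-\log\cosh\chi$, whose slope is $\Lambda\tanh\chi<\Lambda$, so the field contributes a nonnegative flux through it. We conclude that
\begin{equation}\label{flat}
\iint(\gamma-1)f(T,x,p)\,dxdp\leq L\big(\tfrac12\log T\big),
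\end{equation}
and the proof is complete.\qed

\medskip

\noindent We record two consequences. By the Cauchy--Schwarz inequality,
\begin{equation}\label{q1}
\langle|q|\rangle\leq C\sqrt D\qquad\text{and}\qquad\langle|q|\rangle\leq C\sqrt L .
\end{equation}
Moreover, by \eqref{char}, the hyperbolic length of the path $z(\cdot)$ on $[s-a,s+a]$ is $\ell_a(s)=\int_{s-a}^{s+a}|\hat q|\,ds'$. Thus \eqref{lyap} and \eqref{q1} give
\begin{equation}\label{slow}
\langle\ell_a(s)\rangle\to0\quad\text{as }s\to\infty,\qquad\text{for every }a>0 .
\end{equation}

\subsection{The balance of momentum}

\begin{lem}\label{mom}
Let $X(s,z)$ be a $C^1$ vector field with compact support in $z$, and set $\cP(X)=\langle\Lambda q\cdot X\rangle+\int_\D\Lambda^2\cB\,\cE^\perp\cdot X\,dz$. Then
\begin{multline}\label{momid}
\frac d{ds}\cP(X)=\cP(\partial_sX-X)+\Big\langle\frac{q_iq_j\partial_iX_j+\Lambda|q|^2z\cdot X}\gamma\Big\rangle\\
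+\frac12\int_\D\cB^2\dv(\Lambda^2X)\,dz-\int_\D\Big(\cE_i\cE_j-\frac12|\cE|^2\delta_{ij}\Big)\partial_iX_j\,dz .
\end{multline}
\end{lem}

\begin{proof}
Differentiate $\langle\Lambda q\cdot X\rangle$ by means of \eqref{char}. The Lorentz force contributes $\int X\cdot(\varrho\cE+\Lambda^2\cB\cJ^\perp)\,dz$, and by \eqref{max}
\[
\varrho\cE+\Lambda^2\cB\cJ^\perp=\dv\Big(\cE\otimes\cE-\frac12|\cE|^2I\Big)-\frac12\Lambda^2\nabla\cB^2-(\partial_s+1)(\Lambda^2\cB\cE^\perp).
\]
An integration by parts gives \eqref{momid}.
\end{proof}

\section{Properties of limit profiles}\label{profiles}

\noindent In this section only $(H_1)$--$(H_2)$ are assumed. We show that the electric field becomes a stationary electrostatic field.

\begin{lem}\label{limit}
Let $s_k\to\infty$. Along a subsequence, $\cE(s_k)\rightharpoonup\nabla h$ in $L^2(\D)$ and $\varrho(s_k)\to\Delta h$ vaguely in $\D$, where $h\in H^1(\D)$ and $\Phi_{\nabla h}$ is holomorphic.
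\end{lem}

\begin{proof}
Set $\varepsilon_k=\int_{s_k}^{s_k+1}(\sqrt D+D)\,ds$, which tends to zero by \eqref{lyap}. We argue in three steps.

\medskip

\noindent\textbf{Step 1.} \emph{The weak limit.}
We may assume that $\cE(s_k)\rightharpoonup\cE_\infty$ in $L^2(\D)$. For $Y\in C_c^\infty(\D;\R^2)$ and $\sigma\in[0,1]$, the first equation in \eqref{max} and \eqref{q1} give
\[
\Big|\int(\cE(s_k+\sigma)-\cE(s_k))\cdot Y\,dz\Big|\leq C_Y\varepsilon_k .
\]
Hence $\cE(s_k+\sigma)\rightharpoonup\cE_\infty$ for every such $\sigma$. Testing the second equation in \eqref{max} on $(s_k,s_k+1)\times\D$ shows that $\curl\cE_\infty=0$. So $\cE_\infty=\nabla h$, and $\varrho(s_k)\to\Delta h$ by the third equation.

\medskip

\noindent\textbf{Step 2.} \emph{The solenoidal part vanishes strongly.}
Let $w(s),a(s)\in H^1_0(\D)$ solve
\[
-\Delta w=\curl\cE,\qquad-\Delta a=\Lambda^2\cB .
\]
Then $\|\nabla w\|_2\leq C$, and $\|\nabla a\|_2\leq C\sqrt D$ by \eqref{hardy}. By \eqref{max} we have $\partial_sa=-a-w$.

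Fix $\phi_0\in C_c^\infty((0,1)\times\D)$ with $\phi_0\geq0$, and let $\phi(s,z)=\phi_0(s-s_k,z)$. Interior elliptic estimates give $\|\phi a\|_{H^2}\leq C\sqrt D$. Testing the first equation in \eqref{max} with $Y=\nabla^\perp(\phi a)$, we get
\[
\iint\nabla w\cdot\nabla(\phi w)=\iint\Big(\nabla w\cdot\nabla\big((\partial_s\phi-\phi)a\big)-\cB\,\Delta(\phi a)-\cJ\cdot Y\Big).
\]
The first two terms on the right are $O(\varepsilon_k)$. For the third one we use that all particles have the same sign, so that $|\cJ|\leq\varrho=\dv\cE$. This yields
\[
\Big|\int\cJ\cdot Y\,dz\Big|\leq\int\varrho\,|Y|\,dz=-\int\cE\cdot\nabla|Y|\,dz\leq C\|\phi a\|_{H^2}\leq C\sqrt D .
\]
Thus $\iint\nabla w\cdot\nabla(\phi w)\to0$.

By Step 1, $w(s_k+\sigma)\rightharpoonup0$ in $H^1_0(\D)$, hence strongly in $L^2(\D)$, for every $\sigma\in[0,1]$. By dominated convergence $\iint w\nabla w\cdot\nabla\phi\to0$, and therefore
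\begin{equation}\label{solen}
\iint\phi\,|\nabla w|^2\,dz\,ds\to0 .
\end{equation}

\medskip

\noindent\textbf{Step 3.} \emph{Passage to the limit in the stress.}
The field $v=\cE-\nabla^\perp w$ satisfies $\curl v=0$ and $\dv v=\varrho\geq0$, and $v(s_k+\sigma)\rightharpoonup\nabla h$ for every $\sigma\in[0,1]$. Integrate \eqref{momid} in time with $X=\zeta(s-s_k)Y(z)$, where $\zeta\in C_c^\infty(0,1)$ has integral $1$ and $Y\in C_c^\infty(\D;\R^2)$. By \eqref{lyap} and \eqref{q1}, all terms but the last are $O(\varepsilon_k)$. In the last one we may replace $\cE$ by $v$, thanks to \eqref{solen}. Proposition \ref{delort}, applied for each $\sigma$, and dominated convergence then give
\[
\int_\D\Big(\partial_ih\,\partial_jh-\frac12|\nabla h|^2\delta_{ij}\Big)\partial_iY_j\,dz=0 .
\]
This means that $\Phi_{\nabla h}$ is holomorphic.
\end{proof}

\subsection{Proof of Theorem \ref{thm_B}}
(i) Suppose that $t_k\to\infty$ and $\mu_{t_k}\to\mu$. Let $s_k=\log t_k$, and let $h$ be given by Lemma \ref{limit}. The map $K(z)=x/t=2z/(1+|z|^2)$ is an analytic diffeomorphism of $\D$. We claim that the restriction of $\mu$ to $\D$ is the image of $\Delta h$ under $K$. By Proposition \ref{arcs}, this proves (i).

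Along a characteristic, $\log t=s+\log\cosh\chi$ is increasing. Let $s^*\leq s_k$ be the value of $s$ at which $t=t_k$. Take $\varphi\in C_c(\D)$ supported in $\{\chi\leq\chi_0\}$, put $a=\log\cosh(\chi_0+1)$, and consider a characteristic with $\ell_a(s_k)\leq1$.

If $z(s^*)$ lies in the support of $\varphi$, then $s^*\geq s_k-a$. If $z(s_k)$ lies in the support of $\varphi$, then $\chi\leq\chi_0+1$ on $[s_k-a,s_k]$, and again $s^*\geq s_k-a$. So either $\varphi$ vanishes at both points, or their distance is at most $\ell_a(s_k)$. In view of \eqref{slow},
\[
\int\varphi\circ K^{-1}\,d\mu_{t_k}-\int\varphi\,\varrho(s_k)\,dz=\big\langle\varphi(z(s^*))-\varphi(z(s_k))\big\rangle\to0 ,
\]
which is the claim.

\medskip

\noindent(ii) The quantity in (ii) is the $L^\alpha$ norm of the density of $\mu_t$. If it were bounded along a sequence, then $\mu_t$ would have an absolutely continuous limit point of mass $M>0$, against (i).

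\medskip

\noindent(iii) Let $\nu$ be the limit. Since $\tau\leq t$, inequality \eqref{Mor} provides times $t_k\to\infty$ such that $\iint|q|^2f(t_k)\,dxdp/p^0\to0$. Now $|q|$ is the hyperbolic sine of the distance between $\hat p$ and $x/t$ in the Klein model, so $|q|\geq|\hat p-x/t|$. We may assume that $\mu_{t_k}\to\mu$. If $0\leq\varphi\in C_c(\D)$, then $p^0$ is bounded where $\varphi(\hat p)\neq0$, and we obtain
\[
\int\varphi(\hat p)\,d\nu(p)=\lim_{k\to\infty}\iint\varphi(\hat p)f(t_k)\,dxdp\leq\int\varphi\,d\mu .
\]
By (i), $\nu$ is singular. Finally, if $f(t,x+\Xi(t,p),p)$ converged in $L^1$, then $\nu$ would be an integrable function of mass $M$.\qed

\section{The rotation invariant framework}\label{radial}

\noindent From now on we also assume $(H_3)$. By uniqueness, the solution is rotation invariant for all times, and $E_0=\kappa x/|x|^2$ for $|x|\geq R$. Subscripts $r$ and $\theta$ denote radial and angular components, and a prime denotes the derivative with respect to $\chi$. We write
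\[
\cE_r=\frac{\Lambda\,m}{\sinh\chi},\qquad\cE_\theta=\Lambda e,\qquad\cB=b,\qquad(u,v)=2\pi\int_0^\infty uv\,\sinh\chi\,d\chi ,
\]
and $\|u\|^2=(u,u)$. For a function $\varphi(q)$ we introduce the linear density
\[
[\varphi]=2\pi\tau^2\sinh\chi\int\varphi f\,dq,\qquad\text{so that}\quad\langle\varphi\rangle=\int_0^\infty[\varphi]\,d\chi .
\]
Let $N=[1]$ and $J=[\hat q_r]$. Equations \eqref{max} become
\begin{gather}
2\pi m'=N,\qquad2\pi\partial_sm=-J,\label{gauss}\\
(\partial_s+1)b=-\frac{(e\sinh\chi)'}{\sinh\chi},\qquad\partial_se=-b'-\frac{[\hat q_\theta]}{2\pi\sinh\chi}.\label{wave}
\end{gather}
Thus $2\pi m(s,\chi)$ is the enclosed charge, and $0\leq m\leq\kappa$. Under the measure $N\,d\chi$, the variable $m$ has exactly the law $2\pi\,dm$ on $[0,\kappa]$.

Now set
\begin{gather*}
P=[q_r]+2\pi eb\sinh\chi,\qquad\Pi=[q_r^2/\gamma]+\pi(b^2+e^2)\sinh\chi,\\
\Theta=[q_\theta^2/\gamma]+\pi(b^2-e^2)\sinh\chi .
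\end{gather*}
Taking $X=\psi(\chi)\Lambda^{-1}z/|z|$ in Lemma \ref{mom}, with an arbitrary $\psi\in C_c^\infty(0,\infty)$, we find
\begin{equation}\label{bal}
(\partial_s+1)P+\Pi'=\Theta\coth\chi+\frac{mN}{\sinh\chi}.
\end{equation}
The functions $N,J,P,\Pi,\Theta$ vanish for large $\chi$ and are $O(\chi)$ at the origin, locally uniformly in $s$. For this reason no boundary terms appear in the integrations by parts below.

We first add the angular electric field to the dissipation.

\begin{lem}\label{equi}
The function $\widetilde D=D+\|e\|^2$ is integrable on $(s_0,\infty)$. Moreover,
\begin{equation}\label{bounds}
\int_0^\infty\big(|P-J|+\Pi+|\Theta|\big)\,d\chi\leq C\widetilde D,\qquad\int_0^\infty|P|\,d\chi\leq C\min\big(\sqrt D,\sqrt L\big).
\end{equation}
\end{lem}

\begin{proof}
Let $A=(\sinh\chi)^{-1}\int_0^\chi b(\xi)\sinh\xi\,d\xi$. The Cauchy--Schwarz inequality gives $\sup|A|\leq\|b\|$. Since $\sinh\xi/\sinh\chi\leq\exp(\xi-\chi)$ for $\xi\leq\chi$, Young's convolution inequality gives $\|A\|\leq2\|b\|$.

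By \eqref{wave} we have $(\partial_s+1)A=-e$, and hence
\[
\frac d{ds}(e,A)=\|b\|^2-\langle\hat q_\theta A\rangle-\|e\|^2-(e,A)\leq CD-\frac12\|e\|^2 ,
\]
where we used \eqref{q1} and $\|b\|^2\leq D$. As $(e,A)$ is bounded, $\|e\|^2$ is integrable. The bounds \eqref{bounds} follow from \eqref{q1} and from $|q-\hat q|\leq|q|^2/\gamma$.
\end{proof}

\begin{lem}\label{Lzero}
$L(s)\to0$ as $s\to\infty$.
\end{lem}

\begin{proof}
Since $\gamma-1\leq|q|^2/\gamma$, we have $L\leq\widetilde D+U$, where
\[
U=\pi\int_0^\infty\frac{m^2}{\sinh\chi}\,d\chi
\]
is the energy of the radial field. Let $V=\operatorname{artanh}(1/\cosh\chi)$, so that $V'=-1/\sinh\chi$. The multiplier $\psi=V\sinh\chi$ satisfies $0\leq\psi\leq1$ and
\[
\psi'=\psi\coth\chi-1=V\cosh\chi-1\geq0 .
\]
Consequently $\psi'\Pi+\psi\Theta\coth\chi\geq-\pi e^2\sinh\chi$. By \eqref{gauss} we also have $\int VmN\,d\chi=U$. So \eqref{bal} yields
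\[
\Big(\frac d{ds}+1\Big)\int_0^\infty\psi P\,d\chi\geq U-\frac12\|e\|^2 .
\]
Multiply by $\zeta(s-\sigma)$, where $0\leq\zeta\in C_c^\infty(0,1)$ has integral $1$, and integrate in $s$. Using \eqref{bounds} and the monotonicity of $L$, we obtain
\[
L(\sigma+1)\leq C\int_\sigma^{\sigma+1}\big(\sqrt D+\widetilde D\big)\,ds\to0 .\qedhere
\]
\end{proof}

\noindent Multipliers that depend on $m$ produce the quadratic term $N\Pi-JP$. It would be nonnegative if all the particles at a given point had the same $q_\theta$. The next lemma shows that the defect is exponentially small in $s$.

\begin{lem}\label{pos}
We have $\displaystyle N\Pi-JP\geq-\frac{C}{\tau\sinh^2\chi}\,[\,|q|\,]$.
\end{lem}

\begin{proof}
The field contributes $\pi\big(N(b^2+e^2)-2Jeb\big)\sinh\chi$, which is nonnegative because $|J|\leq N$. The particles contribute
\[
[1][q_r\hat q_r]-[\hat q_r][q_r]=\frac12\iint(\hat q_r-\hat k_r)(q_r-k_r)\,d\lambda(q)\,d\lambda(k),
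\]
where $d\lambda=2\pi\tau^2\sinh\chi\,f\,dq$. We claim that
\begin{equation}\label{elem}
(\hat q_r-\hat k_r)(q_r-k_r)\geq-\delta^2,\qquad\delta=|q_\theta-k_\theta| .
\end{equation}

Write $v(a,c)=a/\sqrt{1+a^2+c^2}$, which is an increasing function of $a/\sqrt{1+c^2}$. Let
\[
a^*=k_r\sqrt{\frac{1+q_\theta^2}{1+k_\theta^2}},\qquad\text{so that}\quad v(a^*,q_\theta)=\hat k_r .
\]
The product in \eqref{elem} is negative only if $q_r$ lies between $k_r$ and $a^*$. In that case $|q_r-k_r|\leq|a^*-k_r|\leq|k_r|\delta$. Moreover, since $|\partial_cv(a,c)|\leq|a|/(1+a^2)$,
\[
|\hat q_r-\hat k_r|\leq|v(k_r,q_\theta)-v(k_r,k_\theta)|\leq\frac{|k_r|\,\delta}{1+k_r^2}.
\]
Multiplying the two bounds proves \eqref{elem}.

In the original variables, with $r=|x|$, the angular momentum
\[
rp_\theta+\int_0^rB(t,\xi)\,\xi\,d\xi
\]
is constant along characteristics. Its second term depends only on $(t,x)$, and $q_\theta=p_\theta$. Hence, at each point, the values of $q_\theta$ on the support of $f$ lie in an interval of length $C/(\tau\sinh\chi)$.

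This has two consequences. First, \eqref{elem} gives
\[
N\Pi-JP\geq-\frac{CN^2}{\tau^2\sinh^2\chi}.
\]
Second, since $f$ is bounded, the density of $q_r$ under $\lambda$ is at most $C\tau$. Thus $N\leq C\tau a+[\,|q|\,]/a$ for every $a>0$, and optimizing in $a$ gives $N^2\leq C\tau[\,|q|\,]$. The lemma follows.
\end{proof}

\noindent We can now state the monotonicity formula on which Theorem \ref{thm_C} rests. In its statement, $\partial_s,\partial_\chi,\partial_m$ are the partial derivatives of a function of three independent variables. Inside the integrals, $m=m(s,\chi)$.

\begin{Prop}\label{mono}
Let $\Psi(s,\chi,m)$ be smooth for $s\geq s_0$, $\chi\geq0$, $0\leq m\leq\kappa$. Suppose that $\psi=\partial_\chi\Psi$ satisfies
\begin{equation}\label{adm}
|\psi|\leq C\tanh\chi,\qquad|\partial_\chi\psi|\leq C,\qquad|\partial_s\psi|\leq\frac Cs,\qquad0\leq\partial_m\psi\leq C\sinh^2\chi .
\end{equation}
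Then there is $\mathcal R\in L^1(s_0,\infty)$ such that
\[
\frac d{ds}\left(\langle\Psi\rangle+\int_0^\infty\psi P\,d\chi\right)\geq\Big\langle\partial_s\Psi+\frac{m\psi}{\sinh\chi}\Big\rangle-\mathcal R(s).
\]
\end{Prop}

\begin{proof}
By \eqref{gauss}, we have $\partial_sN+J'=0$ and $N\partial_sm+Jm'=0$. Hence
\[
\frac d{ds}\langle\Psi\rangle=\langle\partial_s\Psi\rangle+\int_0^\infty\psi J\,d\chi .
\]
By \eqref{bal} and \eqref{gauss},
\begin{multline*}
\frac d{ds}\int_0^\infty\psi P\,d\chi=\Big\langle\frac{m\psi}{\sinh\chi}\Big\rangle+\frac1{2\pi}\int_0^\infty\partial_m\psi\,(N\Pi-JP)\,d\chi\\
+\int_0^\infty\big((\partial_s\psi-\psi)P+\Pi\,\partial_\chi\psi+\psi\Theta\coth\chi\big)\,d\chi .
\end{multline*}
Add the two identities. By Lemma \ref{pos}, the term containing $\partial_m\psi$ is at least $-C\langle|q|\rangle/\tau\geq-C/\tau$. By \eqref{bounds}, the remaining error is at most $C(\widetilde D+\sqrt D/s)$ in absolute value. So we may take $\mathcal R=C(\widetilde D+s^{-2})$.
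\end{proof}

\begin{lem}\label{rank}
For every $\varepsilon>0$, the charge of the set $\{|s^{-1}\cosh\chi-m|>\varepsilon\}$ on the hyperboloid $\{\tau=e^s\}$ tends to zero as $s\to\infty$.
\end{lem}

\begin{proof}
We first apply Proposition \ref{mono} with $\Psi=-1/\cosh\chi$. The differentiated quantity is bounded, so
\begin{equation}\label{first}
\int_{s_0}^\infty\Big\langle\frac m{\cosh^2\chi}\Big\rangle\,ds<\infty .
\end{equation}

Next, let
\[
\vartheta(\chi)=\cosh\chi+\frac1{\cosh\chi}-2,\qquad\eta=\frac{\vartheta(\chi)}s\geq0 .
\]
Then $|\eta-s^{-1}\cosh\chi|\leq2/s$ and $\vartheta'=\sinh\chi\tanh^2\chi$. Consequently
\[
0\leq\frac{\vartheta'}s\leq C(1+\eta)\tanh^2\chi,\qquad\frac{|\vartheta''|}s\leq C(1+\eta).
\]
For $k=2,3$ we choose $\Psi=-G_k(\eta,m)$, where
\[
G_k(\eta,m)=\int_m^\eta\frac{y-m}{(1+y)^k}\,dy\geq0 .
\]
We have $\psi=u\vartheta'/s$ with $u=(m-\eta)(1+\eta)^{-k}$. Since
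\[
|u|\leq\frac C{1+\eta},\qquad|\partial_\eta u|\leq\frac C{(1+\eta)^2},\qquad0<\partial_mu\leq\frac1{(1+\eta)^2},
\]
conditions \eqref{adm} hold. Furthermore,
\[
\partial_s\Psi+\frac{m\psi}{\sinh\chi}=\frac us\,(m\tanh^2\chi-\eta)=\frac1s\,\frac{(m-\eta)^2}{(1+\eta)^k}-\frac{um}{s\cosh^2\chi}.
\]
The last term is an integrable error, by \eqref{first}. Therefore $I_k=-\langle G_k\rangle+\int\psi P\,d\chi$ satisfies
\[
\frac{dI_k}{ds}\geq\frac1s\Big\langle\frac{(m-\eta)^2}{(1+\eta)^k}\Big\rangle-\mathcal R_k(s),\qquad\mathcal R_k\in L^1(s_0,\infty).
\]
Since $I_k$ is bounded above, it has a finite limit, and the first term on the right is integrable. By \eqref{bounds} and Lemma \ref{Lzero}, $\int\psi P\,d\chi\to0$. Hence $\langle G_k\rangle$ converges.

Take $k=2$. As $1/s$ is not integrable, there is a sequence of times along which $\eta-m\to0$ in measure. Now take $k=3$. The function $G_3$ is bounded and $G_3\leq(\eta-m)^2/2$, so $\langle G_3\rangle\to0$ along that sequence, and therefore as $s\to\infty$. Since $G_3$ is bounded away from zero on $\{|\eta-m|\geq\varepsilon\}$, the lemma is proved.
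\end{proof}

\section{Proof of Theorem \ref{thm_C}}\label{final}

\noindent It remains to pass from hyperboloids to the slices $\{t=T\}$. Throughout this section, convergence in measure refers to the measure $f_0\,dxdp$ on the set of characteristics.

Put $\bar s=\log T-\log\log T$. Since $\bar s/\log T\to1$, Lemma \ref{rank} shows that the law of
\[
\beta=\frac{\cosh\chi(\bar s)}{\log T}
\]
tends to $2\pi\,dm$ on $[0,\kappa]$. Along a characteristic,
\begin{equation}\label{cross}
\log t-\log T=(s-\bar s)+\log\beta+\log\frac{\cosh\chi(s)}{\cosh\chi(\bar s)} .
\end{equation}
Fix $a>1$, and consider the characteristics with $|\log\beta|\leq a-1$ and $\ell_a(\bar s)\leq1$. On $[\bar s-a,\bar s+a]$, the last term in \eqref{cross} is at most $\ell_a(\bar s)$ in absolute value. So these characteristics reach $\{t=T\}$ at some $s^*$ in that interval, and
\[
\Big|\log\frac{\cosh\chi(s^*)}{\cosh\chi(\bar s)}\Big|\leq\ell_a(\bar s).
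\]
By \eqref{slow}, the charge of the remaining characteristics tends to zero when first $T\to\infty$ and then $a\to\infty$. We conclude that, under $f(T)\,dxdp$,
\begin{equation}\label{pos_law}
\text{the law of }\ \frac{\cosh\chi}{\log T}\ \text{ tends to }\ 2\pi\,dm\ \text{ on }[0,\kappa].
\end{equation}

By \eqref{flat} and Lemma \ref{Lzero}, we have $q\to0$ in measure at time $T$. Undoing the boost,
\[
p_r=\gamma\sinh\chi+q_r\cosh\chi,\qquad p_\theta=q_\theta,\qquad\frac{T-|x|}T=\frac1{\cosh^2\chi\,(1+\tanh\chi)} .
\]
By \eqref{pos_law}, $\chi\to\infty$ in measure, and hence
\[
\frac p{\log T}-\frac{\cosh\chi}{\log T}\,\frac x{|x|}\to0,\qquad\frac{(T-|x|)\log^2T}T-\frac12\Big(\frac{\log T}{\cosh\chi}\Big)^2\to0
\]
in measure. By rotation invariance, $x/|x|$ is uniformly distributed and independent of $\chi$. Together with \eqref{pos_law}, this proves \eqref{law}.

Finally, near the cone $\{|x|=t\}$ we have $f=0$, $B=0$ and $E=\kappa x/|x|^2$. The local conservation of energy therefore gives
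\[
\frac d{dt}\left(\iint p^0f\,dxdp+\frac12\int_{|x|\leq t}(|E|^2+B^2)\,dx\right)=\frac{\pi\kappa^2}t ,
\]
so the quantity in brackets equals $\pi\kappa^2\log t+O(1)$. On the other hand, \eqref{law} and Fatou's lemma imply
\[
\liminf_{t\to\infty}\frac1{\log t}\iint p^0f\,dxdp\geq2\pi\int_0^\kappa m\,dm=\pi\kappa^2 .
\]
Since $\pi\kappa^2=M^2/4\pi$, both assertions in \eqref{kin} follow.\qed

\end{document}
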